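# Limits on Testing Large Changes in Ising Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many samples are needed to decide whether two unknown Ising models on $p$ nodes are equal or $\varepsilon$-far in total variation. The answer is $p^2/\varepsilon+p/\varepsilon^2$, where the previous bounds were $\Omega(p/\varepsilon^2)$ and $O(p^2/\varepsilon^2)$. In particular, detecting a change is as hard as learning both models, even if every weight lies in $[-1,1]$ and the change moves all but $1/p$ of the probability mass. The matching test runs in polynomial time and assumes nothing about the graph or the temperature. We also show that knowing one of the two models makes the problem polynomially easier, though not as easy as a count of parameters suggests. For polynomially bounded weights, the exponent of $p$ in goodness-of-fit testing lies between $4/3$ and $3/2$.

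## 1 Introduction

Many experiments record one system twice: a gene network in healthy and diseased tissue, say, or a population of neurons before and after training. When the recordings are described by a graphical model, the first thing to decide is whether the model changed at all [Sho20].

One can always fit a model to each dataset and compare the fits. Direct comparison methods [LQG+14, FB16] are built on the hope that this is wasteful. Gangrade, Nazer and Saligrama [GNS20] examined that hope for Ising models. They showed that testing for a few edited edges is about as costly as learning the graph, and proposed *large* changes as the regime where testing should pay off. They confirmed this for edge deletions in forests and in high-temperature ferromagnets.

For general models one must first say what makes a change large. Counting edges is not enough, because at low temperature a constant fraction of the edges can be edited with almost no effect on the law [GNS20]. We therefore require the change to be visible in total variation, and study two-sample testing and goodness-of-fit testing.

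> $\mathbb{TST}$: *From i.i.d. samples of two unknown Ising models $P$ and $Q$, decide whether $P=Q$ or $\mathrm{TV}(P,Q)\ge\varepsilon$.*

> $\mathbb{GOF}$: *Make the same decision when $P$ is known exactly.*

Learning a model on $p$ nodes takes $\Theta(p^2/\varepsilon^2)$ samples [DMR20]. Goodness-of-fit tests in the classical families need only the square root of the number of parameters, which here would be $p/\varepsilon^2$. Our question is: *where between these extremes does change detection lie?*

**Contribution.** We answer the question for $\mathbb{TST}$, and rule out both extremes for $\mathbb{GOF}$.

| Problem | Previous bounds | This paper |
|---|---|---|
| $\mathbb{TST}$, weights bounded by any $\beta\in[1,\infty]$ | $p/\varepsilon^2\lesssim n\lesssim p^2/\varepsilon^2$ | $n=\widetilde\Theta(p^2/\varepsilon+p/\varepsilon^2)$ |
| $\mathbb{TST}$, degree $d$, polynomial weights, $\varepsilon=1/3$ | $p\lesssim n\lesssim pd\log p$ | $n=\widetilde\Theta(pd)$ |
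| $\mathbb{GOF}$, polynomial weights, $\varepsilon=1/3$ | $p\lesssim n\lesssim p^2$ | $p^{4/3-\zeta}\le n\le\widetilde O(p^{3/2})$ |

Here $\zeta>0$ is arbitrary, and the polynomial bounding the weights depends on it. The two-sample lower bounds persist when $P$ and $Q$ have nearly disjoint supports and their graphs differ in a constant fraction of the edges. So even the largest changes are, in the worst case, as hard to detect as the models are to learn. The test in the first row uses only linear algebra, and applies equally to discrete Markov random fields of higher order.

*Technical Novelty.* The lower bounds come from distributions designed on an auxiliary space and then compiled into Ising models with every spin observed. For $\mathbb{TST}$, the part that the two models share acts as a secret key that masks their difference. The matching test rests on a dichotomy for logistic models: the least-squares fit to the conditional means either leaves $[-1,1]$ or retains half of their energy. For $\mathbb{GOF}$, we show that the alternatives which pass two moment tests form a set of dimension polynomially smaller than $p^2$.

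### 1.1 Related Work

**Structural Testing.** The papers [GNS17, GNS18, GNS20] compare testing for edge edits with structure learning. The obstructions in [GNS20] are edits with little statistical effect. Ours are different in kind: a single sample would distinguish $P$ from $Q$ if both were known.

**Testing Under Statistical Distances.** Daskalakis, Dikkala and Kamath [DDK19] began the study of $\mathbb{GOF}$ for Ising models. Their general test uses $\widetilde O(p^2d^2\beta^2)$ samples at constant symmetrised KL divergence, and their lower bound is linear in $p$. Improvements are known for forests, for ferromagnets and at high temperature [DDK19, GLP18, BBC+19]. For unrestricted models in total variation, we know of no earlier upper bound below the cost of learning, and no superlinear lower bound. Bezáková et al. [BBC+19] show that $\mathbb{GOF}$ is computationally hard when $P$ is given by its parameters. This does not conflict with our efficient test, which receives samples of $P$. Bayesian networks are treated in [CDKS17, DP17].

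**Unstructured Distributions.** On $D$ points and at constant distance, goodness-of-fit testing needs $\Theta(D^{1/2})$ samples in the worst case [Pan08, VV17], and two-sample testing needs $\Theta(D^{2/3})$ [CDVV14]. Ising models have $D\asymp p^2$ parameters, and our results show that they are polynomially harder on both counts.

**Regression.** It is classical that two samples with a log-linear density ratio form a logistic regression [Qin98]. High-dimensional tests for that model impose conditions on the design [MCL21], which we cannot do. In linear regression, an unknown design covariance is known to obstruct estimation of the signal strength from few samples [VG18, KV18]. Our two-sample lower bound is in this spirit, with the added constraint that the design is itself an Ising model.

**Borrowed Ideas.** Masking by a random hyperplane recalls Blakley's secret sharing [Bla79]. Quadratic penalties for logic gates are standard [BH02]. Our pruning step is a form of the outlier removal of Dunagan and Vempala [DV04]. We also use the row reweighting of Cohen et al. [CLM+15], Maurey's empirical method [Pis81], and Strassen's device of isolating a term by completing a square in an exponent [Str87].

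## 2 Problem Definitions and Notation

An Ising model on $p$ nodes is a law
$$P_\theta(x)\propto\exp\Big(\sum_{i<j}\theta_{ij}x_ix_j\Big),\qquad x\in\{\pm1\}^p .$$
Its graph $G(P_\theta)$ has an edge wherever $\theta_{ij}\neq0$. We write $\mathcal I_d(\beta)$ for the models with maximum degree at most $d$ and all $|\theta_{ij}|\le\beta$, and put $\mathcal I(\beta)=\mathcal I_{p-1}(\beta)$. The value $\beta=\infty$ means that the weights are arbitrary real numbers.

Let $V$ be the span of the constant function and the monomials $x_ix_j$, and let $D=1+\binom p2$ be its dimension. For any two models, $\log(Q/P)\in V$.

Throughout, $p$ is sufficiently large and $\ell=\lceil\log p\rceil$. The letters $c,C$ denote positive absolute constants, and tildes hide powers of $\log p$. A quantity is *negligible* if it is $O(p^{-A})$ for every fixed $A$. The Euclidean norm is $|\cdot|$.

### 2.1 Problem Definitions

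Tests may be randomised, and output $1$ to declare a change. Let $\mathcal J$ be a class of models.

**Two-Sample Testing.** The test $\Psi$ receives $n$ samples from each model. The minimax risk is
$$R^{\rm TST}(n,\varepsilon,\mathcal J)=\inf_\Psi\Big\{\sup_{P\in\mathcal J}P^{\otimes2n}(\Psi=1)+\sup_{\substack{P,Q\in\mathcal J\\ \mathrm{TV}(P,Q)\ge\varepsilon}}(P^{\otimes n}\otimes Q^{\otimes n})(\Psi=0)\Big\}.$$

**Goodness-of-Fit Testing.** The test may depend on $P$, and the minimax risk is
$$R^{\rm GoF}(n,\varepsilon,\mathcal J)=\sup_{P\in\mathcal J}\inf_\Psi\Big\{P^{\otimes n}(\Psi=1)+\sup_{\substack{Q\in\mathcal J\\ \mathrm{TV}(P,Q)\ge\varepsilon}}Q^{\otimes n}(\Psi=0)\Big\}.$$

The sample complexities $n_{\rm TST}(\varepsilon,\mathcal J)$ and $n_{\rm GoF}(\varepsilon,\mathcal J)$ are the least $n$ for which these risks are at most $1/4$.

**Distribution Learning.** Let $n_{\rm DL}(\varepsilon,\mathcal J)$ be the least $n$ for which some estimator satisfies $\mathrm{TV}(\widehat P,P)<\varepsilon$ with probability at least $15/16$, for every $P\in\mathcal J$.

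The three problems are ordered as follows (see §A).

**Proposition 1.** $n_{\rm GoF}(\varepsilon,\mathcal J)\le n_{\rm TST}(\varepsilon,\mathcal J)\le n_{\rm DL}(\varepsilon/4,\mathcal J)$.

Our benchmark is the following result of Devroye, Mehrabian and Reddad, combined with Markov's inequality. They also show that the first rate is optimal.

**Theorem 2** ([DMR20]). *We have $n_{\rm DL}(\varepsilon,\mathcal I(\infty))\le Cp^2/\varepsilon^2$ and $n_{\rm DL}(\varepsilon,\mathcal I_d(\infty))\le Cpd\log p/\varepsilon^2$.*

## 3 Bounds for $\mathbb{TST}$ over $\mathcal I_d(\beta)$

We state the results and explain the ideas here. Full proofs are in §B. The main lower bound needs only weights of unit size.

**Theorem 3.** *For $\beta\ge1$ and $0<\varepsilon\le1-1/p$,*
$$n_{\rm TST}(\varepsilon,\mathcal I(\beta))\ \ge\ \frac{p^2}{\varepsilon\log^Cp}+\frac{c\,p}{\varepsilon^2}.$$

With polynomially large weights, a single logarithm is lost, and the bound extends to sparse graphs.

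**Theorem 4.** *For $C\log p\le d\le p-1$, $\beta\ge p^C$ and $1/p\le\varepsilon\le1-1/p$,*
$$n_{\rm TST}(\varepsilon,\mathcal I_d(\beta))\ \ge\ \frac{c\,pd}{\varepsilon\log p}.$$

For fixed $\varepsilon<1$, both bounds remain true if the tester is also promised that any change edits at least $cpd$ edges, where $d=p-1$ in Theorem 3. The next theorem matches Theorem 3.

**Theorem 5.** *For every $\varepsilon\in(0,1)$,*
$$n_{\rm TST}(\varepsilon,\mathcal I(\infty))\ \le\ C\Big(\frac{p^2\log^2p}{\varepsilon}+\frac{p}{\varepsilon^2}\Big),$$
*and the test runs in time polynomial in $p$ and $1/\varepsilon$. More generally, $C(D\log^2D/\varepsilon+\sqrt D/\varepsilon^2)$ samples suffice for positive laws on any finite set, provided $\log(Q/P)$ lies in the span of $D\ge2$ known $\{-1,0,1\}$-valued functions.*

The general form covers external fields, Potts models and higher-order interactions.

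**Structure of the Bounds.** The term $p/\varepsilon^2\asymp\sqrt D/\varepsilon^2$ is the usual cost of a $\chi^2$ test in $D$ dimensions. The term $D/\varepsilon$ says that about $D$ samples must land in the region of mass $\varepsilon$ where the change occurs. Testing therefore saves a factor $\widetilde\Theta(\min\{1/\varepsilon,p\})$ over learning. The saving is substantial for faint changes and disappears for large ones.

### 3.1 Proof Technique

A *widget* is a family of functions $F$ on a space of bit strings, with associated laws $\pi_F\propto e^F$. Suppose every $F$ in the family is a quadratic polynomial in the wires of one Boolean circuit. We give each wire a spin and penalise incorrect gates. The resulting Ising model outputs, up to negligible error, a sample of $\pi_F$ together with the wire values. These reveal nothing further, because the circuit does not depend on $F$.

For $\mathbb{TST}$, a sample consists of a block label $b$, a sign vector $x$ of length $k\asymp\log p$, and an integer $z$. Each block has a secret vector $a_b$. Under $P$, the value $z$ lies near $\langle a_b,x\rangle$. Under $Q$ it lies near a parallel hyperplane, far enough away that the two laws barely overlap. Yet until a block has received about $k$ samples, a single hyperplane fits both datasets. A product of two indicator wires can address $\widetilde\Omega(p^2)$ blocks, and this gives the quadratic bound. To reach unit weights, we spread each large coefficient over many edges by a Hadamard transform.

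For the upper bound, pool the data and label each point by its source. The labels follow a logistic model, but the design can be very ill-conditioned and the link can be saturated. The following lemma shows that a linear fit is nevertheless enough.

**Lemma 6** (Dichotomy). *Let $\Pi$ be the orthogonal projection onto a subspace $U\subseteq\mathbb R^n$. Let $f\in U$ and $\mu_i=\tanh f_i$. Then either $\|\Pi\mu\|_\infty>1$ or $|\Pi\mu|^2\ge|\mu|^2/2$.*

After discarding $\widetilde O(D)$ points of high leverage, we detect the first case by a maximum and the second by a $\chi^2$ statistic.

**On Tightness.** For unrestricted models the bounds differ by at most a factor $O(\log^3p)$, and they agree up to constants when $\varepsilon\le1/(p\log^2p)$. For degree $d$, Theorems 2 and 4 agree up to $O(\log^2p)$ at fixed $\varepsilon$. We do not determine the joint dependence on $d$ and $\varepsilon$.

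## 4 Testing Against a Known Model

The obstruction above is the unknown key that $P$ and $Q$ share. We now ask how much is gained when $P$ is revealed. Proofs are in §C.

### 4.1 A Test That Beats Learning

**Theorem 7.** *For $\beta\ge1$ and $\varepsilon\in(0,1)$,*
$$n_{\rm GoF}(\varepsilon,\mathcal I(\beta))\ \le\ C\,\frac{p^{3/2}\log p\,\log(p\beta)}{\varepsilon^2}.$$

With Theorem 3, this separates $\mathbb{GOF}$ from $\mathbb{TST}$ and from learning by a factor $\widetilde\Omega(\sqrt p)$, already at unit weights and constant $\varepsilon$.

The test reweights and whitens the sufficient statistics under $P$, and then checks their first and second moments. Some distant alternatives may pass both checks. We prove that these have doubling dimension $\widetilde O(D^{3/4})$, so a union bound disposes of them. We make no claim about running time.

### 4.2 A Superlinear Lower Bound

One might expect a sharper analysis to reach $\widetilde O(p)$. It cannot.

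**Theorem 8.** *For every $\zeta>0$ there is $C_\zeta$ such that, for all large $p$ and all $\beta\ge p^{C_\zeta}$,*
$$n_{\rm GoF}(1/3,\mathcal I(\beta))\ \ge\ p^{4/3-\zeta}.$$

The widget is a uniform law on about $K^4$ points, and an alternative deletes half of them. The deleted half is defined by a product of three secret signs, and it stays hidden for $K^2/2$ samples. The difficulty is to carve it out with only about $K^3$ parameters, and hence about $K^{3/2}$ spins. We represent two of the signs by a sum with one dominant term, whose position is secret. The magnitude of this sum must be cancelled exactly, and the cost of doing so is shared across all inputs to the third sign.

## 5 Discussion

Whether a large change is easier to detect than a model is to learn depends on what is known about the reference. If both models are seen only through samples, it is not easier, up to logarithms. If the reference is known and the weights are polynomially bounded, it is easier by a polynomial factor, but by less than the classical square root.

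Several questions remain. We have not found the exponent for $\mathbb{GOF}$ within $[4/3,3/2]$, and we do not know whether the factor $\log\beta$ in Theorem 7 is needed. Our hard instances are at low temperature and use couplings of both signs. They leave room for better two-sample tests for ferromagnets, or when $\beta d$ is bounded. Finally, our upper bounds concern statistical separation, and do not settle the conjectures of [GNS20] on separation by edge count alone.

# Appendices

## A Appendix to §2

*Proof of Proposition 1.* A tester who knows $P$ can draw its own samples from $P$, which gives the first inequality. For the second, learn both models to accuracy $\varepsilon/4$ and declare a change when $\mathrm{TV}(\widehat P,\widehat Q)\ge\varepsilon/2$. The answer is correct unless one of the estimates fails, so each type of error has probability at most $1/8$. ∎

## B Appendix to §3

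### B.1 Compiling Widgets

Say that a widget on a space $\Omega$ *compiles into* $\mathcal J$ if there is a Markov kernel $\mathsf K$ from $\Omega$ to $\{\pm1\}^p$ with two properties:

- The laws $\mathsf K(\omega,\cdot)$ have disjoint supports.
- Each $\pi_F\mathsf K$ is within negligible total variation of some model in $\mathcal J$, uniformly in $F$.

Such a kernel preserves total variation and turns samples of $\pi_F$ into samples of $\pi_F\mathsf K$. Hence lower bounds of polynomial size for the widget pass to $\mathcal J$, with a negligible loss in separation and risk.

We prove these lower bounds by Le Cam's method. The risk is at least one minus the total variation between a mixture of nulls and a mixture of alternatives, and $\mathrm{TV}\le\frac12\sqrt{\chi^2}$.

Consider a circuit of AND and NOT gates with at most $p$ wires. Each wire is an input or a gate output and takes values in $\{0,1\}$. Let $w^*(\omega)$ list the correct wire values on input $\omega$. The penalty of the gate $w=u\wedge v$ is $uv-2uw-2vw+3w$, and that of $w=\neg u$ is $(u+w-1)^2$. Each penalty is $0$ when its gate is respected and at least $1$ otherwise.

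**Lemma 9** (Gates). *Let $E$ be a polynomial of degree at most two in the wires. Suppose there are $\lambda_i\ge0$ such that every assignment $w$, with input part $\omega$, satisfies*
$$E(w)-E(w^*(\omega))\le\sum_i\lambda_i\mathbf 1\{w_i\ne w_i^*(\omega)\}.$$
*For a gate $g$, let $M_g$ be $\ell^2$ plus the sum of $\lambda_i$ over its output and all wires downstream of it. Then the law proportional to $\exp(E(w)-\sum_gM_g\,\mathrm{pen}_g(w))$ is negligibly far from the law of $w^*(\omega)$, where $\omega\sim\pi_F$ and $F=E\circ w^*$.*

*Proof.* An assignment is determined by $\omega$ and its set $T$ of violated gates. Every incorrect wire is the output of a gate in $T$ or lies downstream of one. So the assignment has weight at most $e^{F(\omega)-\ell^2|T|}$, with equality when $T=\emptyset$. The nonempty sets $T$ therefore have total relative weight at most $(1+e^{-\ell^2})^p-1$. ∎

The hypothesis always holds if every $\lambda_i$ is the sum of the absolute coefficients of $E$.

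After passing to $\pm1$ variables, we remove external fields with a *ghost* spin $x_0$, replacing each term $h_ix_i$ by $h_ix_ix_0$. The resulting model is exactly the law of $\pm(1,x)$ with a fair sign. Unused nodes are left isolated.

The next lemma reduces degrees and weights. The *width* of a node is $W_i=\sum_j|\theta_{ij}|$.

**Lemma 10** (Splitting). *Apply either operation below to an Ising model, and suppose the result has at most $p$ nodes.*

*(a) Replace one node $i$ by a path with couplings $W_i+\ell^2$, and attach its edges to distinct nodes of the path.*

*(b) Replace every node $i$ by a clique of $s_i$ nodes with unit couplings, where $s_i=1$ or $s_i\ge2\sqrt{W_i}+\ell^2$. Join each copy of $i$ to each copy of $j$ with weight $\theta_{ij}/(s_is_j)$.*

*Then the new model is negligibly far from the old one with its coordinates repeated.*

*Proof.* Conditioned on all copies of each node agreeing, the law is exactly as claimed.

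In (a), compare a configuration with the one in which the whole path takes the value of its first spin. Breaking $t\ge1$ path edges costs $2t(W_i+\ell^2)$ in the exponent and gains at most $2W_i$.

In (b), compare with the configuration in which each clique takes its majority value. Having $t\le s_i/2$ dissenters in clique $i$ costs $2t(s_i-t)\ge ts_i$ and gains at most $2tW_i/s_i\le ts_i/2$.

In both cases each defect costs at least $\ell^2/2$. Configurations with defects thus have relative weight at most $(1+e^{-\ell^2/2})^p-1$. ∎

### B.2 The Hyperplane Widget

Let $1/p\le\varepsilon\le1-1/p$ and $\gamma=\varepsilon+p^{-2}$. Let the number of blocks $m\in[4,p^2]$ be a power of two. Put $k=C_0\ell$ for a large integer constant $C_0$, and put $S=m^{1/4}\ell^3$. Let $Z$ be the power of two in $[S\ell^3,2S\ell^3)$.

A configuration is a triple
$$(b,x,z)\in\{0,\dots,m-1\}\times\{\pm1\}^k\times\{-Z,\dots,Z-1\}.$$
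For $a_b\in\mathbb R^k$ and $\eta_b\in\{-1,0,1\}$, define
$$F_{a,\eta}(b,x,z)=-\frac{(z-\langle a_b,x\rangle-\ell^2\eta_b)^2}{2\ell^2}+\mathbf 1\{b=0\}\log\frac{(m-1)(1-\gamma)}{\gamma},$$
and let $\pi_{a,\eta}$ be the corresponding law.

Draw the entries of $a$ independently from $N(0,S^2)$, conditioned to have magnitude at most $S\ell$. Set $\eta_0=0$, and let the other $\eta_b$ be independent fair signs. The null pair is $(\pi_{a,0},\pi_{a,0})$ and the alternative pair is $(\pi_{a,0},\pi_{a,\eta})$.

**Proposition 11.** *Every alternative pair is at distance at least $\varepsilon+p^{-2}/2$. If $n\le m\ell/(8\varepsilon)$, the null and alternative mixtures of the $2n$ samples are at total variation distance $o(1)$.*

*Proof.* Uniformly in $t\in\mathbb R$, Poisson summation gives
$$\sum_{z\in\mathbb Z}e^{-(z-t)^2/2\ell^2}=\ell\sqrt{2\pi}\,\big(1+O(e^{-2\pi^2\ell^2})\big).$$
The terms with $|z-t|\ge\ell^2/2$ make a negligible contribution. All centres $\langle a_b,x\rangle+\ell^2\eta_b$ lie in $[-Z/2,Z/2]$. So $\pi_{a,\eta}$ is negligibly far from the following ideal law:

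- $b=0$ with probability $1-\gamma$, and otherwise $b$ is uniform on the remaining blocks;
- $x$ is uniform and independent of $b$;
- $z$ is a discrete Gaussian on $\mathbb Z$ with width $\ell$ and centre $\langle a_b,x\rangle+\ell^2\eta_b$.

Outside block $0$, the two centres of an alternative pair differ by $\ell^2$. The distance is therefore $\gamma$ up to a negligible error, which proves the first claim.

Since $n\le p^4$, we may now use the ideal laws, and drop the conditioning on $a$, at a cost of $o(1)$. The pairs $(b,x)$ in the $2n$ samples have the same law under both hypotheses and are independent of $(a,\eta)$. For $b\ge1$, let $X_b$ be the $N_b\times k$ matrix whose rows are the vectors $x$ seen in block $b$.

The count $N_b$ is binomial with mean $2n\gamma/(m-1)\le\ell$. Hence $N_b\le6\ell$ except with probability $2^{-6\ell}\le p^{-4}$. A $k\times N$ matrix of independent signs has least singular value at least $\sqrt k-C(\sqrt N+t)$ with probability at least $1-2e^{-t^2}$ [Ver18, Thm. 4.6.1]. Take $t=2\sqrt\ell$ and $C_0$ large. Then, with probability $1-o(1)$, every $b\ge1$ has $N_b\le6\ell$ and $X_bX_b^\top\succeq I$. Condition on such a design.

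Let $y_b\in\{0,1\}^{N_b}$ mark the rows that come from the second dataset. There is a vector $v_b$ with
$$X_bv_b=\ell^2y_b,\qquad |v_b|^2\le6\ell^5 .$$
The vector of centres in block $b$ is $X_ba_b$ under the null and $X_b(a_b+\eta_bv_b)$ under the alternative. Block $0$ has the same law in both cases. By data processing, it suffices to compare the laws of $(a_b+\eta_bv_b)_{b\ge1}$ and $(a_b)_{b\ge1}$. For these,
$$1+\chi^2=\prod_{b\ge1}\cosh\frac{|v_b|^2}{S^2}\le\exp\frac{18m\ell^{10}}{S^4}=e^{18/\ell^2}=1+o(1).\qquad∎$$

To compile the widget, write $z=-\frac12+\sum_{i=0}^{\log_2Z}2^{i-1}z_i$ with signs $z_i$. Let $\xi\in\{\pm1\}^h$ list the constant $1$, the entries of $x$, and the $z_i$, so that $h=O(\ell)$. Expanding the square gives
$$F_{a,\eta}(b,x,z)=\sum_{j,j'}c_b^{jj'}\xi_j\xi_{j'},\qquad |c_b^{jj'}|=O(\sqrt m\,\ell^{12}).\tag{1}$$
The arrays $c_b$ are independent, and they are identically distributed for $b\ge1$. This holds both for $\eta=0$ and for random $\eta$.

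### B.3 Proof of Theorem 4

Choose powers of two $q\asymp p/\ell$ and $\Delta\asymp d/\ell$, with small implied constants and $1\le\Delta\le q$. Take $m=q\Delta$, and write a block as $b=(b_1,b_2,b_3)\in[q/\Delta]\times[\Delta]\times[\Delta]$. Put $\bar\xi_j=(1+\xi_j)/2$, and form the wires
$$L_{g,i,j}=\mathbf 1\{b_1=g,\ b_2=i\}\,\bar\xi_j,\qquad R_{g,i,j}=\mathbf 1\{b_1=g,\ b_3=i\}\,\bar\xi_j .$$

The $q$ indicators of the values of a string of $\log_2q$ bits can be computed together by $O(q)$ gates. So the circuit has $O(qh)$ wires. Trees of double negations reduce the fan-out to two at a constant-factor cost.

Since $\bar\xi$ contains the constant $1$, each $\xi_j$ is linear in $\bar\xi$. Thus (1) is a linear combination of the products $L_{g,i,j}R_{g,i',j'}$, with polynomially bounded coefficients. Each wire occurs in at most $\Delta h$ of these products.

Apply Lemma 9, add the ghost, and split the ghost by Lemma 10(a). The result has $O(qh)\le p$ nodes, degree at most $\Delta h+7\le d$, and weights at most $p^C$. Proposition 11 now gives
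$$n_{\rm TST}\ge\frac{q\Delta\ell}{8\varepsilon}\ge\frac{c\,pd}{\varepsilon\log p}.\qquad∎$$

### B.4 Proof of Theorem 3

**The quadratic term.** Suppose $\varepsilon\ge1/p$. Let $q$ be the largest power of four below $p/\ell^{C_1}$, and take $m=q^2$. The powers of $\ell$ hidden by $\widetilde O$ below do not depend on $C_1$, which is chosen last.

*Spreading the coefficients.* Write $b=(i,i')$ with $i,i'\in\mathbb F_2^{\log_2q}$. Let $H$ be the Hadamard matrix with entries $H_{ui}=\chi_u(i)=(-1)^{\langle u,i\rangle}$, so that $H^2=qI$.

Fix $j,j'$, and regard the coefficients in (1) as a $q\times q$ matrix $c^{jj'}$. Its entries are independent and of size $\widetilde O(q)$. All but one of them have a common mean $\bar c^{jj'}$. Define
$$B^{jj'}=q^{-2}H\big(c^{jj'}-\bar c^{jj'}\mathbf 1\mathbf 1^\top\big)H .$$
Then $c^{jj'}_{ii'}=\bar c^{jj'}+\sum_{u,u'}B^{jj'}_{uu'}\chi_u(i)\chi_{u'}(i')$.

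Let $\|\cdot\|_{\max}$ denote the largest absolute entry. Except with negligible probability, each $B=B^{jj'}$ satisfies
$$\|B\|_{\max}=\widetilde O(1),\qquad \|BH\|_{\max}+\|HB\|_{\max}+\|B\|_{\rm op}=\widetilde O(\sqrt q).\tag{2}$$
Indeed, an entry of $B$ is $q^{-2}$ times a signed sum of $q^2$ independent terms of size $\widetilde O(q)$. An entry of $BH$ or $HB$ is $q^{-1}$ times a signed sum of $q$ such terms. Hoeffding's inequality bounds both.

For the operator norm, a $q\times q$ matrix with independent centred entries bounded by $A$ has norm at most $CA\sqrt q$ with probability at least $1-2e^{-q}$ [Ver18, Thm. 4.4.5]. The one uncentred entry adds only $\widetilde O(1)$ to each quantity in (2).

Condition the priors on (2) holding for both members of the pair. Proposition 11 is unaffected.

*The circuit.* Split $u=(u_1,u_2)$ and $i=(i_1,i_2)$ into halves. Then $\xi_j\chi_u(i)=\alpha\alpha'$, where $\alpha=\xi_j\chi_{u_1}(i_1)$ and $\alpha'=\chi_{u_2}(i_2)$. There are $\widetilde O(\sqrt q)$ indicators $\mathbf 1\{\alpha=\pm1\}$ and $\mathbf 1\{\alpha'=\pm1\}$. Compute each from the inputs by its own circuit of $O(\ell)$ gates, and call these *middle* gates.

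For every $(u,j)$ and all signs $e,e'$, add $T$ separate AND gates computing $\mathbf 1\{\alpha=e\}\mathbf 1\{\alpha'=e'\}$. Call them *leaves*. Here $T$ is a fixed power of $\ell$ with $T^2\ge\|B\|_{\max}$.

Let $L^j_u$ be the sum of these $4T$ leaves with coefficients $ee'/T$. It always lies in $[-2,2]$, and it equals $\xi_j\chi_u(i)$ on a correct assignment. Build $R^{j}_{u}$ from $i'$ in the same way. Then
$$E(w)=\sum_{j,j'}\Big(\bar c^{jj'}\xi_j\xi_{j'}+(L^j)^\top B^{jj'}R^{j'}\Big)$$
agrees with $F_{a,\eta}$ on correct assignments.

*The penalties.* Suppose $L$ and $R$ differ from their correct values $L_*$ and $R_*$ by $\delta$ and $\delta'$. The vectors $L_*,R_*$ are columns of $H$ up to sign, and the entries of $\delta,\delta'$ have magnitude at most $3$. By (2),
$$L^\top BR-L_*^\top BR_*=\delta^\top BR_*+L_*^\top B\delta'+\delta^\top B\delta'\le\widetilde O(\sqrt q)\,\big(\|\delta\|_1+\|\delta'\|_1\big).$$
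So Lemma 9 applies with $\lambda_i=\widetilde O(\sqrt q)$ on the leaves and $\lambda_i=0$ elsewhere. A leaf then has $M_g=\widetilde O(\sqrt q)$. A middle gate has $\widetilde O(\sqrt q)$ leaves downstream, and so has $M_g=\widetilde O(q)$.

*Unit weights.* After passing to spins and adding the ghost, the model has the following properties:

- There are $\widetilde O(q)$ leaves. A leaf has coupling at most $1$ to another leaf, $\widetilde O(\sqrt q)$ to a middle wire, and $\widetilde O(q)$ to the ghost. It has no other couplings.
- There are $\widetilde O(\sqrt q)$ middle wires, each of width $\widetilde O(q)$.
- The $O(\ell)$ inputs and the ghost have width $\widetilde O(q^2)$.

Apply Lemma 10(b) with $s_i=1$ for leaves, $s_i=\sqrt q\,\ell^C$ for middle wires, and $s_i=q\ell^C$ for the inputs and the ghost. For a large integer $C$, all couplings at leaves become at most $1$ in magnitude. So do the others, because $|\theta_{ij}|\le\sqrt{W_iW_j}\le s_is_j$ when neither node is a leaf.

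The number of nodes is $\widetilde O(q)$, which is at most $p$ once $C_1$ is large. The widget therefore compiles into $\mathcal I(1)$, and Proposition 11 gives $n_{\rm TST}\ge q^2\ell/(8\varepsilon)$.

**The linear term.** This is the known random matching bound [DDK19, CDKS17], which we include for completeness. Suppose $\varepsilon\le1/2$. Let $P$ be uniform, $r=\lfloor p/2\rfloor$ and $\tau=C\varepsilon/\sqrt p$. For a uniform permutation $\rho$ of $[r]$ and fair signs $\eta_i$, let
$$Q(x)=2^{-p}\prod_{i\le r}\big(1+\tau\eta_ix_ix_{r+\rho(i)}\big).$$
Then $Q\in\mathcal I_1(1)$. Its distance from $P$ is that between $r$ fair signs and $r$ signs of mean $\tau$, which is at least $\varepsilon$ for large $C$.

Let $N$ count the fixed points of a uniform permutation of $[r]$. For $t\ge0$ we have $\mathbb E(1+t)^N=\sum_{j\le r}t^j/j!\le e^t$. Hence the mixture of the $Q^{\otimes n}$ satisfies
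$$1+\chi^2\le\mathbb E\cosh(n\tau^2)^N\le e^{\cosh(n\tau^2)-1}.$$
This is less than $2$ when $n\tau^2\le1$. So $n_{\rm TST}\ge n_{\rm GoF}\ge cp/\varepsilon^2$.

**Combining the bounds.** Both apply when $1/p\le\varepsilon\le1/2$. Below this range the linear term dominates, and above it the quadratic term does. ∎

**Adding a structural promise.** Fix $\varepsilon<1$, and run either construction on half of the nodes. On an even number $N\asymp p$ of the others, place an independent ferromagnet whose graph changes under the alternative.

For Theorem 3, use unit weights on the complete graph and on the balanced complete bipartite graph. In both graphs, any $t\le N/2$ nodes have at least $tN/4$ boundary edges. For Theorem 4, use weights $\ell^2$ on a path and on its $\lfloor d/2\rfloor$-th power.

The defect count in Lemma 10 shows that each of these models is negligibly far from the uniform law on the two constant configurations. The lower bounds are therefore unchanged up to constants, while the graphs now differ in $\Omega(pd)$ edges. This is the freezing effect used in [GNS20].

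### B.5 Proof of Theorem 5

We prove the general statement, with $V$ the span of the $D$ given functions. Put $\lambda=1/(8\log(100n))$. The test is as follows.

1. Draw fair signs $Y_1,\dots,Y_n$. Let $Z_i$ be the $i$-th sample of $Q$ if $Y_i=1$, and the $i$-th sample of $P$ otherwise.
2. For $I\subseteq[n]$, let $\Pi$ be the orthogonal projection onto $U_I=\{(f(Z_i))_{i\in I}:f\in V\}$. Start with $I=[n]$. While some $\Pi_{ii}>\lambda$, delete the first such $i$ and recompute $\Pi$.
3. Declare a change if $\|\Pi Y_I\|_\infty>1/2$, or if $T=\sum_{i\ne j}\Pi_{ij}Y_iY_j$ exceeds $10\sqrt D$.

The projections are computed by exact linear algebra on matrices with entries in $\{-1,0,1\}$, so the running time is polynomial.

*Proof of Lemma 6.* On $[-1,1]$, let
$$\psi(t)=\sum_{k\ge1}\frac{t^{2k}}{2k(2k-1)}.$$
This function is convex, has derivative $\operatorname{artanh}t$, and satisfies $t^2/2\le\psi(t)\le t^2$. Suppose $u=\Pi\mu$ lies in $[-1,1]^n$. Since $\psi'(\mu_i)=f_i$ and $u-\mu$ is orthogonal to $f$,
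$$|u|^2\ge\sum_i\psi(u_i)\ge\sum_i\psi(\mu_i)+\langle f,u-\mu\rangle\ge|\mu|^2/2.\qquad∎$$

**Lemma 12** (Pruning). *Step 2 deletes at most $D+D\log n/\lambda$ indices.*

*Proof.* The lattice $U_I\cap\mathbb Z^I$ spans $U_I$. Let $\Gamma$ be the Gram determinant of a basis of this lattice, with $\Gamma=1$ if $U_I=\{0\}$. It is a positive integer. Initially $\Gamma\le n^D$ by Hadamard's inequality, since at most $D$ vectors with entries in $\{-1,0,1\}$ generate a sublattice of full rank.

Suppose the deleted index has $\Pi_{ii}<1$. Let the columns of $A$ be a lattice basis, and let $a^\top$ be row $i$ of $A$. Then
$$\det(A^\top A-aa^\top)=(1-\Pi_{ii})\det(A^\top A).$$
The shortened columns generate a full-rank sublattice of the new lattice. So $\Gamma$ is multiplied by at most $e^{-\lambda}$.

Suppose instead that $\Pi_{ii}=1$. Then $e_i\in U_I$, and the old lattice is the orthogonal sum of $\mathbb Ze_i$ and the new one. So $\Gamma$ is unchanged and the dimension drops by one.

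There are thus at most $D\log n/\lambda$ deletions of the first kind and at most $D$ of the second. ∎

Now take $n\ge C(D\log^2D/\varepsilon+\sqrt D/\varepsilon^2)$. Considering $\varepsilon\ge1/D$ and $\varepsilon<1/D$ separately shows that $n$ exceeds any prescribed multiple of $D\log^2(D/\varepsilon)/\varepsilon$ when $C$ is large. By Lemma 12, at most $n\varepsilon/4$ indices are deleted.

Condition on $Z_1,\dots,Z_n$, which determine $I$ and $\Pi$. The labels are then independent, with means
$$\mu_i=\frac{Q(Z_i)-P(Z_i)}{Q(Z_i)+P(Z_i)}=\tanh f(Z_i),\qquad f=\tfrac12\log(Q/P)\in V .$$
Since $\sum_j\Pi_{ij}^2=\Pi_{ii}\le\lambda$, Hoeffding's inequality gives
$$\Pr\big(\|\Pi(Y_I-\mu_I)\|_\infty\ge1/2\big)\le2ne^{-1/(8\lambda)}=1/50.\tag{3}$$

The off-diagonal part of $\Pi$ has operator norm at most $1$ and squared Frobenius norm at most $D$. Expanding $T$ in the centred labels therefore gives
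$$\mathbb ET\ge|\Pi\mu_I|^2-\lambda|\mu_I|^2,\qquad \operatorname{Var}T\le4|\mu_I|^2+2D.\tag{4}$$

If $P=Q$, then $\mu=0$ and $\mathbb ET=0$. By (3) and Chebyshev's inequality, the probability of a false alarm is at most $1/25$.

Suppose that $\mathrm{TV}(P,Q)\ge\varepsilon$. Before conditioning, the $|\mu_i|$ are independent, lie in $[0,1]$, and have mean $\mathrm{TV}(P,Q)$. So $\sum_{i\le n}|\mu_i|\ge n\varepsilon/2$ except with probability $4/(n\varepsilon)$. On this event $\|\mu_I\|_1\ge n\varepsilon/4$, and hence
$$|\mu_I|^2\ge n\varepsilon^2/16\ge C\sqrt D/16 .$$

Apply Lemma 6. If $\|\Pi\mu_I\|_\infty>1$, then by (3) the change is declared with probability at least $49/50$. Otherwise (4) gives $\mathbb ET\ge|\mu_I|^2/3$, and Chebyshev's inequality gives the same conclusion for large $C$. The total risk is below $1/4$. ∎

## C Appendix to §4

### C.1 Proof of Theorem 7

If $\varepsilon<D^{-1/2}$, the claim follows from Theorem 5 and Proposition 1. So assume $\varepsilon\ge D^{-1/2}$, and set
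$$L=2D/\varepsilon,\qquad \delta=10^{-6}\varepsilon^{3/2}D^{-1/4}.$$
For large $p$ these satisfy
$$\delta\le10^{-6}\varepsilon^2,\qquad 1\le\delta L\le D^{3/4},\qquad \sqrt L/\delta=O(D^{3/4}/\varepsilon^2).$$

**Reweighting.** The following is a form of the row reweighting lemma of [CLM+15].

**Lemma 13.** *There is a function $w:\{\pm1\}^p\to[0,1]$ with $P(w<1)\le D/L$ such that $\|wf\|_\infty^2\le L\,\mathbb E_P(wf)^2$ for all $f\in V$.*

*Proof.* Let $a(x)\in\mathbb R^D$ list a basis of $V$. For $t>0$, put
$$M_w=tI+\mathbb E_P[w^2aa^\top],\qquad \tau_w=w^2\,a^\top M_w^{-1}a .$$
The functions $w$ with values in $[0,1]$ and $\tau_w\le L$ form a nonempty compact set. Choose one that maximises $\sum_xw(x)$.

Raising $w(x)$ does not raise $\tau_w$ at any other point. So $\tau_w(x)=L$ whenever $w(x)<1$. Since $\mathbb E_P\tau_w\le D$, we get $P(w<1)\le D/L$.

By Cauchy–Schwarz, $w^2\langle v,a\rangle^2\le L\,v^\top M_wv$ for every $v$. Now let $t\to0$ along a subsequence on which $w$ converges. ∎

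Let $\phi(x)$ list an $L^2(P)$-orthonormal basis of the space $wV$. Then $|\phi(x)|^2\le L$ everywhere. For a model $Q$, put $\Sigma_Q=\mathbb E_Q\phi\phi^\top$ and
$$s(Q)=|\mathbb E_Q\phi-\mathbb E_P\phi|^2+\|\Sigma_Q-I\|_F^2/L .$$

**Alternatives with $s(Q)>\delta$.** Let $\Phi=(\phi,\ L^{-1/2}\phi\phi^\top)$, and define
$$U=\frac1{n(n-1)}\sum_{i\ne j}\big\langle\Phi(X_i)-\mathbb E_P\Phi,\ \Phi(X_j)-\mathbb E_P\Phi\big\rangle .$$
Under $Q$, this statistic has mean $s=s(Q)$. If $\kappa$ is the Frobenius norm of $\operatorname{Cov}_Q\Phi$, then
$$\operatorname{Var}U\le\frac{4s\kappa}{n}+\frac{2\kappa^2}{n(n-1)}.$$
Since $|\langle\Phi(x),\Phi(x')\rangle|\le2|\langle\phi(x),\phi(x')\rangle|$, we have
$$\kappa^2\le\mathbb E_{Q\otimes Q}\langle\Phi(X),\Phi(X')\rangle^2\le4\|\Sigma_Q\|_F^2\le8L(1+s).$$
Thus $\kappa\le\sqrt{8L}$ under $P$, and $\kappa\le4s\sqrt L/\delta$ when $s>\delta$. By Chebyshev's inequality, the test $U>\delta/2$ separates these two cases, with each error at most $1/20$, once $n\ge C\sqrt L/\delta$.

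**The remaining alternatives.** Let $\mathcal A$ be the set of $Q\in\mathcal I(\beta)$ with $\mathrm{TV}(P,Q)\ge\varepsilon$ and $s(Q)\le\delta$. Define $v_Q$ by $w\log(Q/P)=\langle v_Q,\phi\rangle$, and measure distances in $\mathcal A$ by $|v_Q-v_{Q'}|$. Since $|\log(Q/P)|\le2\beta p^2$, the diameter of $\mathcal A$ is at most $4\beta p^2$.

For $Q,Q'\in\mathcal A$,
$$\sum_xw\,(Q-Q')\log\frac Q{Q'}=\langle\mathbb E_Q\phi-\mathbb E_{Q'}\phi,\ v_Q-v_{Q'}\rangle\le2\sqrt\delta\,|v_Q-v_{Q'}|.\tag{5}$$
Every summand on the left is nonnegative.

**Lemma 14** (Halving). *Let $\rho\ge3456\sqrt\delta$. Any subset of $\mathcal A$ of diameter at most $\rho$ can be partitioned into at most $\exp(C\delta L\log L)$ sets of diameter at most $\rho/2$.*

*Proof.* Fix $Q_0$ in the subset. For another member $Q$, put
$$v=v_Q-v_{Q_0},\qquad t=\log(Q/Q_0),\qquad g=wt=\langle v,\phi\rangle .$$
Let $h(y)=y^2/(2+|y|)$, which is $1$-Lipschitz and vanishes at $0$. Using $|t|\ge|g|$ and $\tanh y\ge y/(1+y)$ for $y\ge0$, we get
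$$w\,(Q-Q_0)\,t=(Q+Q_0)\,|g|\tanh(|t|/2)\ge Q_0\,h(g).$$
So (5) gives $\mathbb E_{Q_0}h(g)\le2\sqrt\delta\rho$.

Next we replace $Q_0$ by a law of small support. Draw $N=\lceil400L^2\rceil$ points $z_i$ from $Q_0$. Let $\widehat{\mathbb E}$ be their empirical mean, and let $\widehat\Sigma=\widehat{\mathbb E}\phi\phi^\top$. Then $\mathbb E\|\widehat\Sigma-\Sigma_{Q_0}\|_F^2\le L^2/N$. By symmetrisation and the contraction inequality [LT91, Thm. 4.12],
$$\mathbb E\sup_{|v|\le\rho}\big|(\widehat{\mathbb E}-\mathbb E_{Q_0})\,h(\langle v,\phi\rangle)\big|\le4\rho\sqrt{L/N}\le\sqrt\delta\rho/5 .$$
By Markov's inequality, we can fix the points so that, for all $Q$ in the subset at once,
$$\|\widehat\Sigma-I\|_F\le2\sqrt{\delta L},\qquad \widehat{\mathbb E}h(g)\le\alpha:=3\sqrt\delta\rho .$$

At most $16\delta L$ eigenvalues of $\widehat\Sigma$ are below $1/2$. Let $\Pi$ project onto the eigenvectors of the other eigenvalues. Let $A$ be the inverse of $\widehat\Sigma$ on the range of $\Pi$, extended by zero. Since $\widehat\Sigma v=\widehat{\mathbb E}[g\phi]$,
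$$v=(I-\Pi)v+\widehat{\mathbb E}\big[g\mathbf 1_{|g|\le2}\,A\phi\big]+\widehat{\mathbb E}\big[g\mathbf 1_{|g|>2}\,A\phi\big].$$
We approximate each term to within $\rho/12$.

*First term.* It lies in a ball of radius $\rho$ and dimension at most $16\delta L$. This ball has a $\rho/12$-net of size at most $25^{16\delta L}$.

*Second term.* We have $\widehat{\mathbb E}[g^2\mathbf 1_{|g|\le2}]\le4\alpha$ and $\|A\widehat\Sigma A\|_{\rm op}\le2$. By Cauchy–Schwarz, the term has norm at most $\sqrt{8\alpha}\le\rho/12$. We approximate it by zero.

*Third term.* We have $\widehat{\mathbb E}[|g|\mathbf 1_{|g|>2}]\le2\alpha$. So the term is a convex combination of the $2N$ vectors $\pm2\alpha A\phi(z_i)$, each of norm at most $12\rho\sqrt{\delta L}$. Draw $k=\lceil144^2\delta L\rceil$ of these vectors independently according to that combination. Their average has mean squared error at most $(\rho/12)^2$. So one of the $(2N)^k$ possible averages is within $\rho/12$.

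Every $v$ is therefore within $\rho/4$ of one of $25^{16\delta L}(2N)^k$ fixed points. Group the models by the nearest such point. ∎

Apply Lemma 14 repeatedly, for $O(\log(p\beta))$ rounds. This partitions $\mathcal A$ into $M$ cells of diameter at most $3456\sqrt\delta$, where
$$\log M=O\big(D^{3/4}\log p\,\log(p\beta)\big).$$

Let $G=\{w=1\}$, so that $P(G^c)\le\varepsilon/2$. Take $Q,Q'$ in the same cell. By Cauchy–Schwarz, the inequality $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$, and (5),
$$\Big(\sum_G|Q-Q'|\Big)^2\le2\sum_G\frac{(Q-Q')^2}{Q+Q'}\le6912\,\delta\le(\varepsilon/4)^2 .$$

Pick one $Q'$ in each cell, and let $B=\{x\in G:Q'(x)<P(x)\}$. Then $P(B)-Q'(B)\ge\varepsilon-P(G^c)\ge\varepsilon/2$. Hence $P(B)-Q(B)\ge\varepsilon/4$ for every $Q$ in that cell.

**The test.** Declare a change if $U>\delta/2$, or if one of the $M$ sets $B$ has empirical frequency at most $P(B)-\varepsilon/8$. By Hoeffding's inequality, the risk is at most
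$$\tfrac1{10}+(M+1)e^{-n\varepsilon^2/32}.$$
This is below $1/4$ at the stated sample size. ∎

### C.2 Proof of Theorem 8

Fix a large even integer $\nu$, depending on $\zeta$. For an integer $r$, put
$$K=2^{\nu r},\qquad K_0=2^{\nu+4},\qquad K'=(2K_0)^r=K^{1+5/\nu},\qquad \Lambda=4K_0 .$$
Take the largest $r$ with $K^{3/2+6/\nu}\le p$. If $\nu$ is large enough, then $K^2/2\ge p^{4/3-\zeta}$ for all large $p$.

**A separated sumset.** We first find a set $A\subseteq\{0,\dots,K_0-1\}^r$ of size $K$ such that distinct points of $U=A+A$ are at squared distance more than $r$.

At most $2^r\binom{2r}r\le8^r$ integer vectors satisfy $\|v\|_1\le r$. Choose a prime $q\in(8^r,16^r]$. A random linear form modulo $q$ vanishes on a given nonzero such vector with probability $1/q$. So some form vanishes on none of them.

One level set of this form contains at least $K_0^r/16^r=K$ points of the box. Let $A$ consist of $K$ of them. A nonzero difference $v$ of points of $U$ lies in the kernel of the form, so $|v|^2\ge\|v\|_1>r$.

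Since $|U|\le K'$, we can assign to the points $u\in U$ distinct characters $\chi_u$ of the group $\mathbb G=\mathbb F_2^{\log_2K'}$.

**The widget.** A configuration is
$$(b,j,x,t,y)\in[K]\times[K]\times A\times\mathbb G\times\{\pm1\},$$
where $x$ is encoded by its index in $A$. The null is $F=0$, which gives the uniform law.

For an alternative, draw independently and uniformly, for each $b$, a point $a_b\in A$ and functions $\sigma_b:U\to\{\pm1\}$ and $\tau_b:[K]\to\{\pm1\}$. Define
$$g_b(x,t)=\sum_{u\in U}\sigma_b(u)\chi_u(t)\,\Lambda^{2\langle u,a_b+x\rangle-|u|^2},\qquad F=\ell^2\Big(y\,\tau_b(j)\,g_b(x,t)-|g_b(x,t)|\Big).$$

The exponent of $\Lambda$ equals $|a_b+x|^2-|u-a_b-x|^2$. So the term $u=a_b+x$ has magnitude at least $1$, and all other terms together are at most $K'\Lambda^{-r}=2^{-r}$ times as large. This term therefore determines the sign of $g_b$, and $|g_b|\ge1/2$. Put
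$$h_b(j,x,t)=\tau_b(j)\,\sigma_b(a_b+x)\,\chi_{a_b+x}(t).$$
Then $F=0$ when $y=h_b$, and $F\le-\ell^2$ otherwise. Hence $\pi_F$ is negligibly far from the law with density $1+yh_b$ relative to the null. That law is at distance $1/2$ from the null.

**Indistinguishability.** Take two independent alternatives, and mark the second with primes. The inner product of their densities under the null is $1+K^{-1}\sum_bR_b$, where $R_b=\mathbb E_{j,x,t}[h_bh_b']$. By orthogonality of characters,
$$R_b=\mathbf 1\{a_b=a_b'\}\,\bar\sigma_b\,\bar\tau_b,$$
where
$$\bar\sigma_b=\frac1K\sum_{x\in A}(\sigma_b\sigma_b')(a_b+x),\qquad \bar\tau_b=\frac1K\sum_{j}(\tau_b\tau_b')(j).$$
Given $a_b$ and $a_b'$, these are independent averages of $K$ fair signs. The standard sub-Gaussian bounds give
$$\mathbb Ee^{K\bar\sigma_b\bar\tau_b/2}\le\mathbb Ee^{K\bar\sigma_b^2/8}\le2/\sqrt3 .$$
The $R_b$ are independent, and $a_b=a_b'$ has probability $1/K$. So for $n=K^2/2$ samples, the mixture of alternatives satisfies
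$$1+\chi^2=\mathbb E\Big(1+\frac1K\sum_bR_b\Big)^n\le\big(\mathbb Ee^{KR_1/2}\big)^K\le\Big(1+\frac{2/\sqrt3-1}{K}\Big)^K<1.2 .$$
Every test on at most $K^2/2$ samples therefore has risk at least $3/4-o(1)$.

**Compiling.** Split the bits of $j$ into halves $(j_1,j_2)$, and those of the index of $x$ into halves $(x_1,x_2)$. Each half takes $\sqrt K$ values.

The term $|g_b(x,t)|$ does not depend on $j$ or $y$. It is thus a linear combination of the products
$$\mathbf 1\{(b,x_1)=\cdot\}\ \mathbf 1\{(x_2,t)=\cdot\}.$$
The other term factors as
$$y\,\tau_b(j)\,g_b(x,t)=\sum_{u\in U}\Big[\tau_b(j)\sigma_b(u)\Lambda^{2\langle u,a_b\rangle-|u|^2}\Big]\Big[y\chi_u(t)\Lambda^{2\langle u,x\rangle}\Big].$$
The first bracket depends on the configuration only through $(b,j)$. So this term is a linear combination of the products
$$\mathbf 1\{(b,j_1)=\cdot\}\ \mathbf 1\{(j_2,\ y\chi_u(t),\ \langle u,x\rangle)=\cdot\},\qquad u\in U .$$

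None of these indicators depends on $(a,\sigma,\tau)$. The inner product $\langle u,x\rangle$ takes at most $2rK_0^2$ values, so there are $O_\nu(r\sqrt K\,K')$ indicators in all.

Looking up the vector $x$ from its index takes $K\,\mathrm{poly}(r)$ gates, and each indicator then takes $\mathrm{poly}(r)$ more. For large $r$, the wires and the ghost together number at most $K^{3/2+6/\nu}\le p$.

All coefficients are at most $\ell^2K'\Lambda^{8rK_0^2}\le p^{O_\nu(1)}$ in magnitude. By Lemma 9, the widget compiles into $\mathcal I(p^{C_\zeta})$. The null becomes a single known model, and every alternative is at distance $1/2-o(1)\ge1/3$ from it. Hence $n_{\rm GoF}\ge K^2/2\ge p^{4/3-\zeta}$. ∎
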